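\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\title{Glauber Dynamics of the Widom--Rowlinson Gas:\\
Equilibrium Interfaces Exist in Dimension Four but Not in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reversible states of the Glauber dynamics of the continuum
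Widom--Rowlinson gas, that is, its Gibbs measures, are studied at
large activity. In $\R^3$, each of them is shown to be a mixture of
the two homogeneous phases. In $\R^d$ with $d\geq4$, states with a
planar interface are constructed, so that translation symmetry is
spontaneously broken. The mean square width of an interface of linear
size $L$ is proved to be of order $\log L$ for $d=3$ and bounded for
$d\geq4$, as capillary wave theory predicts. Both results follow from
one estimate for the stress tensor conditioned on the interface. The
symmetry of this tensor turns the estimate into an infrared bound,
which requires neither reflection positivity nor convexity.
\end{abstract}

\noindent {\it Key words:} Glauber dynamics, Widom--Rowlinson model,
Gibbs measure, interface, capillary waves, stress tensor, infrared bound

\vskip.2cm

\noindent {\it MSC (2020):} 82B21; 82B24; 60K35; 82C22.

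\section{Introduction}

An infinite system of particles in $\R^d$ is specified by its state, a
probability measure on locally finite configurations, and a Markov
generator prescribes how the state changes in time. For the Glauber
dynamics with a repulsive pair potential $\phi$, Finkelshtein,
Kondratiev and Kozitsky~\cite{FKK} constructed this evolution and
showed that the Vlasov scaling reduces it to a nonlocal kinetic
equation. For two types of particles which repel each other, the same
procedure gives~\cite{FKKO}
\begin{equation}\label{kin}
 \frac{d}{dt}\varrho_t^\pm=-\varrho_t^\pm+\varkappa\exp(-\phi*\varrho_t^\mp).
\end{equation}
At large activity $\varkappa$, this system has two stable constant
solutions. The equation for a planar front between them is
one-dimensional whatever the value of $d$. Whether such a front
corresponds to an equilibrium state of the particles is a classical
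question in the theory of fluids. Capillary wave
theory~\cite{BLS,Wer} predicts that the answer depends on $d$: the mean
square displacement of an interface of size $L$ should grow as $\log L$
for $d=3$ and stay bounded for $d\geq4$.

We prove this prediction for the Widom--Rowlinson gas~\cite{WR}, in
which particles of opposite types must keep a distance of at least $1$.
Its Glauber dynamics has the generator
\begin{equation}\label{gen}
 (\mathcal{L}F)(\gamma)=\sum_{\pm}\Big\{\sum_{x\in\gamma^\pm}
 [F(\gamma\setminus x)-F(\gamma)]
 +\varkappa\int_{A^\pm(\gamma)}[F(\gamma\cup x^\pm)-F(\gamma)]\,dx\Big\},
\end{equation}
where $A^\pm(\gamma)$ is the set of points at distance more than $1$
from $\gamma^\mp$. The reversible states are the Gibbs measures.
Ruelle~\cite{Ru} proved that at large $\varkappa$ there are two
homogeneous ones, $\mu^+$ and $\mu^-$; see also~\cite{CCK,DH}, and
\cite{GJ,DR} for recent work on uniqueness and on homogeneous phase
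coexistence in continuum. For $d=2$, all Gibbs measures are translation
invariant by a theorem of Richthammer~\cite{Ri}. For $d\geq3$, we know
of no earlier result deciding whether this is so. Lattice systems
behave differently. The Ising model has no interface states for
$d=2$~\cite{Ai,Hi}, but has them for $d=3$~\cite{Do}, and so does the
lattice Widom--Rowlinson model~\cite{BLPO}. Those interfaces are held
in place by the lattice. The capillary wave picture is known for
effective models of a height function with a convex gradient
interaction~\cite{BLL}.

In Theorem~\ref{three} we show that for $d=3$ and large $\varkappa$
every Gibbs measure is a mixture of $\mu^+$ and $\mu^-$. This is the
main result of Section~3. In Section~4 we force an interface into a
torus of side $L$. Theorem~\ref{width} states that its mean square
width is bounded above and below by multiples of $\log L$ for $d=3$,
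and is bounded for $d\geq4$. In Theorem~\ref{four} we deduce that for
$d\geq4$ there are Gibbs measures which are not translation invariant.
Section~5 contains some comments.

The main tool is a bounded version of the Irving--Kirkwood stress
tensor~\cite{IK}. The identities it obeys are of the kind used by
Mermin~\cite{Me}, Wertheim~\cite{Wer}, and Gruber and Martin~\cite{GM}.
We show that, after conditioning on the interface, the bulk of the
fluid drops out of the variance of its divergence. For $d=3$, this
makes a two-dimensional Mermin--Wagner argument possible. In the
opposite direction we use the symmetry of the tensor, which lies behind
the physical principle that the stiffness of a fluid interface equals
its tension, cf.~\cite{TZ}. It gives an equation for the height itself,
whose errors need only be small relative to the height. This step is
in the spirit of Allard's regularity theory~\cite{Al}, and its outcome
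resembles the infrared bound of~\cite{FSS}.

\section{The basic notions and the model}

\subsection{The model}

A configuration is a pair $\gamma=(\gamma^+,\gamma^-)$ of locally
finite subsets of $\R^d$. It is {\it admissible} if $|x-y|\geq1$ for
all $x\in\gamma^+$, $y\in\gamma^-$. For a bounded $\Lambda$ and an
admissible $\xi$, take two independent Poisson processes of intensity
$\varkappa$ in $\Lambda$, extend them by $\xi$ outside $\Lambda$, and
condition on admissibility. The resulting law is $\mu^\xi_\Lambda$. A
measure $\mu$ on admissible configurations is {\it Gibbs in} $U$ if
these are its conditional laws for all bounded $\Lambda\subset U$.
By~\cite{NZ}, this is equivalent to
\begin{equation}\label{GNZ}
 \mu\Big(\sum_{x\in\gamma^\pm\cap U}H(x,\gamma\setminus x)\Big)
 =\varkappa\,\mu\Big(\int_{U\cap A^\pm(\gamma)}H(x,\gamma)\,dx\Big),
 \qquad H\geq0 .
\end{equation}
For $U=\R^d$, this is the detailed balance condition for (\ref{gen}),
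and $\mu$ is called a Gibbs measure. The density of $\mu^\xi_\Lambda$
with respect to the Poisson measure is at most $e^{2\varkappa|\Lambda|}$.
Hence measures which are Gibbs in sets increasing to $\R^d$ have a
subsequence converging on all bounded local functions, and the limit is
a Gibbs measure.

We write $\Lambda_r=[-r,r)^d$, $\|F\|=\sup|F|$, and $|\cdot|$ for
volume. Constants $C$ depend only on $d$ and on fixed smooth cutoffs. A
subscript shows a further dependence. Constants $C'$ and $c'$ may
depend on $\varkappa$ and on the auxiliary parameters, but never on the
size of the system.

\subsection{The contours}

Divide $\R^d$ into unit cubes, called {\it blocks}, and these into
{\it cells} of side $\delta$. The small number $\delta$ will be fixed
in Section~4 in terms of $d$ alone, and $\varkappa$ is always supposed
to be large enough for the given $\delta$. Put
$\ell=1-3\sqrt d\,\delta>0.99$. The {\it pattern} of a configuration
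is the function $\omega$ equal to $\pm1$ on cells containing a $\pm$
particle and to $0$ on empty cells. Points at which $\omega$ takes the
values $1$ and $-1$ are more than $\ell$ apart. The set
$G=G(\omega)=\{\omega=0\}$ is called the {\it gap}. Relative to a
constant pattern, the Gibbs weight of $\omega$ is
\begin{equation}\label{w}
 w(\omega)=e^{-\beta|G|}\pi(\omega),\qquad
 \beta=\delta^{-d}\log(e^{\varkappa\delta^d}-1).
\end{equation}
Here $\pi(\omega)$ is the probability that independent Poisson
configurations in the occupied cells, conditioned to be nonempty, form
an admissible one. It can only increase when the set of pairs of
opposite cells at distance less than $1$ decreases.

Two blocks are adjacent if their closures meet. A block is {\it bad} if
it, or a block adjacent to it, contains an empty cell. Otherwise
$\omega$ is constant on all these blocks. A {\it contour} is a
connected component $\Gamma$ of the bad blocks, together with the
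restriction of $\omega$ to it, taken up to sign.

Consider a pattern with finitely many bad blocks, on $\R^d$ or on a
cylinder $(\R/L\Z)^{d-1}\times\R$. It is a product of patterns
$\omega_\Gamma$ with one contour each, unique up to signs, and $w$
factorizes accordingly. To see this, give each block $B$ a sign
$\epsilon_B$, equal to $\omega$ if $B$ has no empty cell. For adjacent
blocks, put $c_\Gamma(B,B')=\epsilon_B\epsilon_{B'}$ if both lie in
$\Gamma$ and $c_\Gamma(B,B')=1$ otherwise. The product of $c_\Gamma$
around any three mutually adjacent blocks is $1$, and so is its product
around any loop far from $\Gamma$. Hence
$c_\Gamma(B,B')=\epsilon^\Gamma_B\epsilon^\Gamma_{B'}$ with
$\epsilon^\Gamma=\epsilon$ on $\Gamma$. One takes $\omega_\Gamma=\omega$
on $\Gamma$ and $\omega_\Gamma=\epsilon^\Gamma$ elsewhere. Conversely,
patterns with disjoint nonadjacent contours can be multiplied. To
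{\it erase} a contour is to drop its factor. The {\it hull} of a contour
in $\R^d$ is its union with the bounded components of its complement,
and we normalize $\omega_\Gamma=1$ outside the hull.

Every contour obeys $|\Gamma|\leq C_\delta|G\cap\Gamma|$. The usual
count of connected sets gives, for any finite set $T$ of blocks,
\begin{equation}\label{count}
 \sum e^{-C_\delta(|S|+|T|)}\leq1 .
\end{equation}
The sum is over all finite sets $S$ of blocks whose components each
meet or are adjacent to $T$, and over all patterns on $S\cup T$. Since
$\beta\to\infty$ with $\varkappa$, any fixed fraction of the exponent
in (\ref{w}) outweighs this entropy.

Let $\cK$ be a set of blocks in which the configuration is frozen, and
let $\omega_0$ be a pattern which agrees with it and has no bad blocks
outside $\cK$. Fix a finite family of {\it allowed} contours, whose
hulls do not touch $\cK$. The {\it contour gas} over the
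{\it background} $\omega_0$ is obtained as follows. Choose disjoint
nonadjacent allowed contours with probability proportional to the
product of their weights. Then place the particles outside $\cK$
according to the pattern $\omega_0\prod\omega_\Gamma$. The next lemma
is standard; its proof is the swapping argument of~\cite{vdB}.

\begin{lemma}\label{gas}
Given $p>0$, for large $\varkappa$ there are Gibbs measures $\mu^\pm$,
exchanged by the flip of types, with the following properties. Let $F$
and $F'$ depend on finite sets of blocks $A$ and $A'$.
\begin{itemize}
\item[(a)] In any contour gas and under $\mu^\pm$, the probability that
the hull of a contour meets $A$ is at most $p|A|$, and
$|\Cov(F,F')|\leq C|A|\,\|F\|\,\|F'\|e^{-\dist(A,A')}$.
\item[(b)] If the $r$-neighborhood of $A$ avoids $\cK$, $\omega_0=\pm1$
in it, and all contours in it are allowed, then
$|\E F-\mu^\pm(F)|\leq p|A|\,\|F\|e^{-r}$.
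\end{itemize}
\end{lemma}
\begin{proof}
Take two independent gases and call the components of the union of
their contours clusters. A given set $S$ is a cluster with probability
at most $C_\delta^{|S|}e^{-\beta|S|/C_\delta}$. Call a cluster relevant
if the hull of one of its contours meets $A$. The probability that
there is a relevant cluster of diameter at least $r$ is then at most
$p|A|e^{-r}/2$. Exchange between the two samples the relevant clusters,
with their particles, and the particle positions in the rest of $A$.
This exchanges the two values of $F$. It preserves the product measure
on the event that the relevant clusters lie where the two gases allow
the same contours. This proves (b) with a second gas in place of
$\mu^\pm$.

Thus the gases with background $\pm1$ in growing cubes converge. Their
limits $\mu^\pm$ are Gibbs measures and obey (b). For two copies of one
gas and disjoint $A$, $A'$, the exchange does not affect $F'$ unless a
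relevant cluster has diameter at least $\dist(A,A')$. This yields (a).
\end{proof}

Our program is as follows:
\begin{itemize}
\item Estimate the stress conditioned on a frozen set $\cK$, see
Proposition~\ref{fisher}.
\item Take for $\cK$ the contours attached to the boundary of a cube,
and classify the states for $d=3$, see Theorem~\ref{three}.
\item Take for $\cK$ an interface in a torus and find its width, see
Theorems~\ref{width} and~\ref{four}.
\end{itemize}

\section{The homogeneous states}

\subsection{The stress tensor}

For $y\in\gamma^\pm$, let $S(y)$ be the set of unit vectors $\nu$ such
that $y+\nu\in A^\mp(\gamma\setminus y)$. The points $y+\nu$ are called
{\it exposed}. Up to a set of zero area, they form the boundary of the
union of the unit balls around $\gamma^\pm$. Define a matrix-valued
measure
\begin{equation}\label{sig}
 \sigma^0=\varkappa(\one_{A^+}+\one_{A^-})I\,dx+
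 \frac{\varkappa}{2}\sum_{y\in\gamma^+\cup\gamma^-}\int_{S(y)}
 \nu\otimes\nu\int_0^1\delta_{y+s\nu}\,ds\,d\nu ,
\end{equation}
where $d\nu$ is the surface measure. Fix a smooth even probability
density $\eta$ supported in the unit ball and put
$\sigma=\eta*\sigma^0$. The matrix $\sigma(x)$ is symmetric, is
invariant under the flip of types, and depends only on the particles
within distance $3$ of $x$. The cone over $S(y)$ has volume $|S(y)|/d$
and lies in the Voronoi cell of $y$ in $\gamma^\pm$, so the cones of
one type are disjoint. Hence
\begin{equation}\label{bd}
 |\sigma(x)|+|\nabla\sigma(x)|\leq C\varkappa .
\end{equation}
Fix a unit vector $e$. For a smooth compactly supported $\tau$, set
\[
 j(x)=\sigma(x)e,\qquad S_\tau=\int\nabla\tau(x)\cdot j(x)\,dx,\qquad
 F_t(\gamma)=F(\gamma+te).
\]
In this subsection, $\mu$ is Gibbs in the $20$-neighborhood of the
support of $\tau$.

\begin{lemma}\label{ward}
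Let a bounded $F$ depend on a bounded open set $A$. Suppose that $\tau$
equals a constant $c$ within distance $3$ of $A-se$ for $0\leq s\leq t$.
Then
\begin{equation}\label{WI}
 c\,[\mu(F)-\mu(F_t)]=\int_0^t\mu(F_sS_\tau)\,ds .
\end{equation}
Moreover, $\mu(S_\tau)=0$ for every $\tau$.
\end{lemma}
\begin{proof}
We may take $\mu=\mu^\xi_\Lambda$. By the monotone class theorem, we may
also take $F=\exp(-\sum_\pm\sum_{x\in\gamma^\pm}u^\pm(x))$ with
$0\leq u^\pm\in C_0^\infty(A)$. Put $\theta=\eta*\tau$. First replace
the pair factor $\one_{|x|\geq1}$ by a mollification $g$, and let
$b^\pm(x)=\varkappa\prod_{y\in\gamma^\mp}g(x-y)$. Integrate by parts
along the field $\theta e$ in each particle position, and sum over the
number of particles. We obtain
\begin{align*}
 -c\frac{d}{ds}\mu(F_s)=\mu\Big(F_s\Big[&\int\partial_e\theta\,(b^++b^-)\,dx\\
 &+\iint\partial_eg(z)\,(\theta(y+z)-\theta(y))\,b^+(y)b^-(y+z)\,dy\,dz\Big]\Big).
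\end{align*}
The integration variables in the bracket are the positions of the one
or two particles singled out by the derivative. Whenever the integrand
is nonzero they lie outside $A-se$, and hence do not enter $F_s$.

Now remove the mollification. The measures converge in total variation,
and $b^\pm\to\varkappa\one_{A^\pm}$ in $L^1_{\rm loc}$ for each
$\gamma$. The $y$-integral thus converges uniformly in $|z|\leq2$ to a
continuous function, while $\partial_eg\,dz$ tends weakly to
$(\nu\cdot e)\,d\nu$ on the unit sphere. So the double integral
converges boundedly to
\[
 \varkappa^2\iint(\nu\cdot e)(\theta(y+\nu)-\theta(y))
 \one_{A^+}(y)\one_{A^-}(y+\nu)\,dy\,d\nu .
\]
Apply (\ref{GNZ}) to one half of this in the variable $y$, and to the
other half in the variable $y+\nu$. As
$\theta(y+\nu)-\theta(y)=\int_0^1\nu\cdot\nabla\theta(y+s\nu)\,ds$, the
bracket becomes $\int\nabla\theta\cdot\sigma^0e=S_\tau$. The last claim
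is the case $F=1$, $A=\emptyset$.
\end{proof}

Take $\tau=1$ on a ball of growing radius. By (\ref{WI}) and
Lemma~\ref{gas}(a), the measures $\mu^\pm$ are invariant under all
translations.

Next we compute $\mu(S_\tau^2)$. Let $\zeta$ be smooth, equal to $1$
for $|x|\leq7$ and to $0$ for $|x|\geq8$. Put
$\tau_x=\zeta(\cdot-x)(\tau-\tau(x))$. The function $\tau-\tau_x$
equals $\tau(x)$ near $x$. Apply Lemma~\ref{ward} to it with $F=j(x)$,
so that $F_t=j(x-te)$, and differentiate at $t=0$. This gives
\begin{equation}\label{loc}
 \mu(j(x)S_\tau)=\mu(j(x)S_{\tau_x})+\tau(x)\,\partial_e\mu(j(x)).
\end{equation}
Multiply by $\nabla\tau(x)$ and integrate. The last term contributes
$-\mu(S_{\tau\partial_e\tau})=0$, and hence
\begin{equation}\label{second}
 \mu(S_\tau^2)=\int\nabla\tau(x)\cdot\mu(j(x)S_{\tau_x})\,dx .
\end{equation}
For $\mu^\pm$, the last term of (\ref{loc}) vanishes pointwise, so that
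\begin{equation}\label{pure}
 \mu^\pm(j(x)S_{\tau_x})=\int\Cov_{\mu^\pm}\big(j(x),\nabla\tau(x')\cdot j(x')\big)dx' .
\end{equation}
By Lemma~\ref{gas}(a), (\ref{pure}) extends to bounded $\tau$ with
bounded gradient. By a partition of unity, (\ref{loc}) and
(\ref{second}) also hold on the torus of Section~4, and so does the
next statement.

\begin{proposition}\label{fisher}
Suppose that, conditionally on a $\sigma$-algebra $\cG$, the measure
$\mu$ is a contour gas. Let $0\leq D(x)\leq\dist(x,\cK)$ be
$\cG$-measurable and such that all contours lying within distance
$D(x)-1$ of $x$ are allowed. Then
\[
 \E\big[\E(S_\tau|\cG)^2\big]\leq C'\int|\nabla\tau(x)|\,\tau^*(x)\,\E e^{-D(x)/4}\,dx,
\]
where $\tau^*(x)=\sup_{x'}e^{-|x-x'|/4}|\nabla\tau(x')|$.
\end{proposition}
\begin{proof}
Subtract the mean conditional variance of $S_\tau$ from (\ref{second}).
The left-hand side then equals $\E\int\nabla\tau(x)\cdot R(x)\,dx$, where
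\[
 R(x)=\E(j(x)S_{\tau_x}|\cG)-\int\Cov\big(j(x),\nabla\tau(x')\cdot j(x')\,\big|\,\cG\big)dx' .
\]
By (\ref{pure}), the same expression vanishes for $\mu^\pm$. We compare
the two by Lemma~\ref{gas}. The first terms differ by at most
$C'\tau^*(x)e^{-D(x)}$. With $r=|x-x'|$, the covariances differ by at
most
\[
 C'|\nabla\tau(x')|\min\{e^{-r},e^{r-D(x)}\}
 \leq C'\tau^*(x)e^{-D(x)/4}e^{-r/4}.
\]
Integration over $x'$ completes the proof.
\end{proof}

\subsection{The states in dimension three}

\begin{theorem}\label{three}
Let $d=3$ and let $\varkappa$ be large. Then every Gibbs measure has
the form $\alpha\mu^++(1-\alpha)\mu^-$ with $\alpha\in[0,1]$.
Furthermore, let $r\geq3$ and $L\geq100r$ be integers, let $F$ depend
on $\Lambda_r$, and let $a\in\R^3$, $|a|\leq r$. Then, for every
boundary condition $\xi$,
\begin{equation}\label{rate}
 \big|\mu^\xi_{\Lambda_L}(F(\cdot+a))-\mu^\xi_{\Lambda_L}(F)\big|
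 \leq\frac{C'\|F\|\,|a|}{\sqrt{\log(L/r)}}.
\end{equation}
\end{theorem}

Let the {\it seed} consist of $\Lambda_L^c$, of $\Lambda_{2r}$, and of
a straight row of blocks joining them. Let $\cK$ be the seed together
with all bad blocks connected to it through bad blocks. Let $\cG$ be
generated by $\cK$ and the configuration in it. Given $\cG$, the only
condition on the remaining particles is that the blocks outside $\cK$
and adjacent to it are not bad. As $\cK$ is connected and unbounded,
the conditional law of $\mu^\xi_{\Lambda_L}$ is the gas of all contours
which do not touch $\cK$. The proof of the theorem rests on the
following estimate.

\begin{lemma}\label{area}
For integers $5r\leq R\leq L$, the mean number of blocks of
$\cK\cap\Lambda_R$ outside the seed is at most $C'R^2$.
\end{lemma}
\begin{proof}
Let $T$ consist of the outer layer of $\Lambda_{R-4}$ and of the blocks
of this cube which are adjacent to the seed but not in it. Then
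$|T|\leq CR^2$. Let $M$ be the number of bad blocks joined to $T$ by a
chain of bad blocks in $\Lambda_{R-4}$. It depends on $\Lambda_{R-3}$,
and it suffices to bound its mean.

Let $\mu'$ be the gas with background $+1$ in which the contours in
$\Lambda_{R-1}$ are allowed. It is the Gibbs measure in $\Lambda_R$
with empty boundary condition, conditioned on $\omega=1$ in the two
outer layers. We have
\[
 \mu'(e^M)\leq\prod_{\Gamma\cap T\neq\emptyset}
 \big(1+w(\omega_\Gamma)e^{|\Gamma|}\big)\leq e^{|T|}.
\]
Consider densities on $\Lambda_{R-3}$ with respect to
$\mu^\emptyset_{\Lambda_{R-3}}$. That of $\mu^\xi_{\Lambda_L}$ is at
most $e^{C'R^2}$. That of $\mu'$ is at least $e^{-C'R^2}$, as one sees
by leaving the third layer empty. Thus $\E e^M\leq e^{C'R^2}$, and we
apply Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{three}.]
Write $a=te$ and $\lambda=\log(L/r)$. Choose $\tau$ equal to $1$ for
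$|x|\leq5r$ and to $0$ for $|x|\geq L/8$, with
$|\nabla\tau(x)|\leq C/(\lambda|x|)$. Then also
$\tau^*(x)\leq C/(\lambda|x|)$. For $D(x)=\dist(x,\cK)$ and
$5r\leq R\leq L/8$, Lemma~\ref{area} applied in $\Lambda_{3R}$ gives
\[
 \int_{R\leq|x|\leq2R}\E e^{-D(x)/4}\,dx\leq C'R^2 .
\]
Hence each dyadic shell contributes at most $C'\lambda^{-2}$ in
Proposition~\ref{fisher}, and
$\E[\E(S_\tau|\cG)^2]\leq C'/\lambda$. The functions $F_s$,
$0\leq s\leq t$, are $\cG$-measurable. Thus (\ref{rate}) follows from
(\ref{WI}) and the Cauchy--Schwarz inequality.

Letting $L\to\infty$, we see that every Gibbs measure $\mu$ is
translation invariant. We finish as in~\cite{GMS}. For a bounded local
$F$, write $\mu(F)$ as the average of the means of its translates by
$x\in\Z^3\cap\Lambda_L$, and condition on $\cG$, taking $r=3$. By
Lemma~\ref{area}, the mean fraction of those $x$ within distance $m$ of
$\cK$ is at most $C'm^3/L$. For any other $x$, by Lemma~\ref{gas}(b)
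the conditional mean is within $C_Fe^{-m}$ of $\mu^\pm(F)$, according
to the sign of $\omega_0(x)$. Let $\alpha$ be a limit point of the mean
fraction of $x$ with $\omega_0(x)=1$. Letting $L\to\infty$ and then
$m\to\infty$, we get $\mu(F)=\alpha\mu^+(F)+(1-\alpha)\mu^-(F)$.
\end{proof}

\begin{remark}
For $d=2$, no conditioning is needed. The bound (\ref{bd}) and
(\ref{second}) give $\mu(S_\tau^2)\leq C'/\lambda$, and hence
(\ref{rate}), for every $\varkappa$. This recovers the result
of~\cite{Ri} for the present model.
\end{remark}

\section{The states with an interface}

\subsection{The twisted torus}

Let $d\geq3$, $n=d-1$, and write $x=(y,s)$ with $s\in\R$. Let $L$ be a
large power of $2$, $\T=(\R/L\Z)^n$ and $N=L^d$. Take the two Poisson
processes in $\T\times[0,N)$, extend them to $\T\times\R$ by the rule
$\gamma^\pm+Ne_d=\gamma^\mp$, and condition on admissibility. The
resulting law $\PP$ is translation invariant. The bad blocks and
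$\sigma$ have period $N$, and so live on the torus $\T\times\R/N\Z$. By
{\it layer} $t$ we mean the blocks with $t\leq s<t+1$.

Call a contour {\it small} if it fits in a cube of side $\sqrt L$, and
{\it large} otherwise. Let $\cK$ be the union of the large contours,
and let $\cG$ be generated by $\cK$ and the configuration in it. Given
$\cG$, we have the gas of the small contours not touching $\cK$, over
the background $\omega_0$ obtained by erasing them. If $\Xi(\cK)$ is
its partition function, then, with a normalizing constant $Z$,
\begin{equation}\label{Xi}
 \PP(\omega_0)=w(\omega_0)\Xi(\cK)/Z,\qquad
 \Xi(\cK')\geq e^{-|\cK'\setminus\cK|}\,\Xi(\cK).
\end{equation}
The inequality holds because the contours touching a given block have
total weight at most $1$. By (\ref{count}), the sum of
$e^{-\beta|G|/10}$ over all nonempty families of large contours, with
their signs, is at most $e^{-\sqrt L}$. Comparison with the background
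which has just one empty layer now gives
\begin{equation}\label{glob}
 \E\exp\big(0.9\beta|G(\omega_0)|\big)\leq e^{(\beta+3)L^n},\qquad
 \E|\cK|\leq C'L^n .
\end{equation}

A contour in $\T\times\R$ is {\it odd} if $\omega_\Gamma$ has opposite
signs at the two ends of the cylinder. Such a contour meets every
vertical column of blocks. Let $\Omega$ be the event that $\cK$ is a
single contour and $|\cK|\leq N/4$. If $|\cK|\leq N/4$, we can cut the
torus along a layer free of $\cK$. At least one large contour is then
odd, and the others can be erased without decreasing $\Xi$. Together
with (\ref{glob}), this shows that
\begin{equation}\label{Om}
 \PP(\Omega^c)\leq C'e^{-\sqrt L}.
\end{equation}

An {\it interface} is a pattern $\omega$ on $\T\times\R$ with a single
finite contour $\Gamma$, equal to $+1$ far below and to $-1$ far above.
Its mean height is
\[
 \bar v=L^{-n}\int\Big(\frac{1+\omega}{2}-\one_{s<0}\Big)dx .
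\]
On $\Omega$, the background lifts to an interface, defined up to
vertical shifts by multiples of $2N$. We shift it by an integer so that
$\bar v\in[0,1)$. From now on $\omega$, $\Gamma$ and $G$ refer to this
{\it centered} interface. For a random function $f$ on $\T$, put
$\langle f\rangle=\E[\one_\Omega L^{-n}\int f\,dy]$. The mean square
width of the interface is
\[
 \cH=\cH_L=\Big\langle\int s^2\one_G\,ds\Big\rangle .
\]
It is finite, and $\langle\int\one_G\,ds\rangle\leq C'$ by (\ref{glob}).
The main results of this section are the following.

\begin{theorem}\label{width}
Let $\varkappa$ be large. For all large $L$, we have
$c'\log L\leq\cH_L\leq C'\log L$ with $c'>0$ if $d=3$, and
$\cH_L\leq C'$ if $d\geq4$.
\end{theorem}

Let $B^\pm_t$ be the event that the cube $[0,1)^d+te_d$ is nonempty and
contains only particles of type $\pm$.

\begin{theorem}\label{four}
Let $d\geq4$ and let $\varkappa$ be large. There is a Gibbs measure
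$\mu$ on $\R^d$ such that $\mu(B^+_{-t})\geq3/4$ and
$\mu(B^-_t)\geq3/4$ for all large integers $t$. In particular, it is
not translation invariant.
\end{theorem}

\subsection{The volume of the gap}

For an interface $\omega'$ of vertical extent at most $N/2$, let
$W(\omega')=2Nw(\omega')\Xi(\Gamma')/Z$. This is the probability that
the background comes from some integer vertical shift of $\omega'$.
For a box $Q$ made of blocks, let $\partial Q$ be the set of its blocks
adjacent to $Q^c$.

\begin{lemma}\label{box}
For every box $Q$ with sides at most $3L/4$,
\[
 \E\big[\one_\Omega\exp\big(\beta(0.9|G\cap Q|-1.05|\partial Q|)\big)\big]\leq C' .
\]
\end{lemma}
\begin{proof}
We may suppose that $\Gamma$ meets $Q$. Make $\partial Q$ empty and
give the rest of $Q$ the sign $+$. The result $\omega'$ is an
interface, and by (\ref{w}) and (\ref{Xi}),
\[
 W(\omega')\geq W(\omega)\exp\big(\beta|G\cap Q|-(\beta+C)|\partial Q|\big).
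\]
Each component of $\Gamma\cap Q$ meets $\partial Q$, and
$|\Gamma\cap Q|\leq C_\delta|G\cap Q|+|\partial Q|$. By (\ref{count}),
the sum of $e^{-\beta|G\cap Q|/10}$ over the preimages of $\omega'$ is
at most $e^{C_\delta|\partial Q|}$. It thus remains to sum $W(\omega')$
over all interfaces, centered or not, whose contour contains a fixed
block. This sum is at most the mean number of blocks of $\cK$ in one
column, which is bounded by (\ref{glob}).
\end{proof}

Let $h(y)=\sup\{s:\omega(y,s)=1\}$ and $G^+=\{h(y)<s<h(y)+1\}$.
Likewise, let $G^-$ consist of the unit intervals just below
$\inf\{s:\omega(y,s)=-1\}$. We show that, far from the plane $s=0$, the
gap is mostly a single sheet of unit thickness.

\begin{lemma}\label{excess}
We have
$\big\langle\int_{\pm s>0}s^2\one_{G\triangle G^\pm}\,ds\big\rangle\leq C\delta\cH+C'$.
\end{lemma}
\begin{proof}
The two signs are treated alike, so consider $s>0$. Fix an integer
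$t\geq20$. Let $V_t=|G\cap\{s\geq t\}|$ and $J_t=|\{y:h(y)\geq t\}|$.
As $G$ contains the intervals $(h(y),h(y)+\ell)$, we have
$J_t\leq2V_t$. Let $T_t$ and $M_t$ be the numbers of blocks of $\Gamma$
in layer $t-1$ and in the layers $\geq t/2$, respectively. Suppose that
$\Gamma$ reaches layer $t$. Since it is connected and $\omega$ is
centered, it meets all layers from $1$ to $t$. In particular,
$M_t\geq t/2$.

We truncate $\omega$. Leave the layers below $t$ unchanged. Make empty
those blocks of layer $t$ which are adjacent to a block of layer $t-1$
containing a $+$ cell, and give everything else the sign $-$. Call the
result $\omega''$, and its bad set $\Gamma''$. The block below a new
empty block is either in $\Gamma$ or entirely $+$, so there are at most
$J_t+T_t$ new empty blocks. No new pair of opposite cells at distance
less than $1$ appears. Now erase all contours of $\omega''$ except one
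odd contour $\Gamma'$, and let $b$ be the volume of the erased gaps. We
obtain an interface $\omega'$ with
\begin{equation}\label{gain}
 W(\omega')\geq W(\omega)\exp\big(\beta(V_t-J_t-T_t+b)-CM_t\big).
\end{equation}

Next we count the preimages of $\omega'$. Consider the blocks of layer
$t-1$ which contain a $+$ cell. Each component of this set contains a
block of $\Gamma$: either it is the whole layer, or one of its blocks
is adjacent to a block with no $+$ cell. Hence $\Gamma\cup\Gamma''$ is
connected. Let $S=(\Gamma\cup\Gamma'')\setminus\Gamma'$, and let $T$ be
the part of $\Gamma'$ in the layers $\geq t-2$. A block of $S$ adjacent
to $\Gamma'$ is not in $\Gamma''$, and so lies in a layer $\geq t-1$.
Thus every component of $S$ is adjacent to $T$. Also
$|S|+|T|\leq CM_t+C_\delta b$. On $\Gamma'\setminus T$, the patterns
$\omega$ and $\omega'$ agree up to one common sign. Therefore $\omega$
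is determined by $\omega'$, this sign, the set $S$, and the restriction
of $\omega$ to $S\cup T$. By (\ref{count}), the sum of
$e^{-C_\delta(M_t+b)}$ over the preimages is at most $e^{-t}$, for a
suitable $C_\delta$.

At most $N$ vertical shifts of one interface occur as images. Hence, by
(\ref{gain}),
\[
 \E\exp\big(\one_\Omega[\beta(V_t-J_t-T_t)-C_\delta M_t]\big)\leq1+Ne^{-t},
\]
where the term $1$ covers $\Omega^c$ and the case in which $\Gamma$
does not reach layer $t$. By Jensen's inequality,
\begin{equation}\label{exc}
 \E\one_\Omega(V_t-J_t)\leq\E\one_\Omega(T_t+C_\delta M_t/\beta)+\log(1+Ne^{-t}).
\end{equation}
Looking at each vertical line separately, we get
\[
 |(G\triangle G^+)\cap\{s\geq t+1\}|\leq V_t-J_t+2(1-\ell)J_t .
\]
Multiply by $tL^{-n}$, sum over $t$, and use (\ref{exc}). The quantity
in the lemma is then at most
\[
 C\delta\cH+\frac{C_\delta}{\beta}\cH
 +C_\delta\Big\langle\int|s|\one_G\,ds\Big\rangle+C' .
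\]
Finally, take $\beta$ large and use $C_\delta|s|\leq\delta s^2+C'$.
\end{proof}

\subsection{The stress near the interface}

For a function $f$, let
$\mathcal{A}f(x)=\frac12[f(x+\ell e_d/2)+f(x-\ell e_d/2)]$. In the
centered coordinates, define
\begin{gather*}
 \Sigma=\varkappa^{-1}\mathcal{A}\big(\E(\sigma|\cG)-\mu^+(\sigma)\big),\qquad
 g=\mathcal{A}(\eta*\one_G),\\
 \chi(x)=\frac12+\frac1{2\ell}\int_{-\ell/2}^{\ell/2}(\eta*\omega)(x+te_d)\,dt .
\end{gather*}
The function $\chi\in[0,1]$ is a smoothed indicator of the lower phase.
Since opposite signs do not occur at distance $\ell$,
\begin{equation}\label{var}
 |\partial_s\chi|\leq g/\ell .
\end{equation}
Let $\Pi=I-e_d\otimes e_d$. The deviation from a horizontal membrane
under tension is measured by
\[
 E=\one_{|s|\leq L}|\Sigma-\Pi\,\partial_s\chi|+|\nabla_y\chi|+|g+\partial_s\chi| .
\]
Write $Q_r=x+[-r,r]^d$. Put $Y(x)=\int_Ge^{-|x-x'|}dx'$, and
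$X(x)=|(G\triangle G^\pm)\cap Q_{30}|$ for $\pm s>0$.

\begin{lemma}\label{flat}
Let $\rho>0$ be small, $\delta\leq\rho^3$, and $\varkappa$ large. With
$o=e^{-\sqrt L/4}\one_{|s|\leq L}$, we have on $\Omega$
\[
 E+\chi(1-\chi)\leq CY+o,\qquad E\leq C\sqrt\rho\,Y+C_\rho X+o .
\]
\end{lemma}
\begin{proof}
If the pattern is constant and nonzero near $x$, then
$\sigma(x)=\varkappa I$. Use (\ref{bd}) together with
Lemma~\ref{gas}(a) near $\Gamma$, and with Lemma~\ref{gas}(b) elsewhere.
We see that conditioning on the absence of small contours around $x$,
and replacing $\mu^+(\sigma)$ by $\varkappa I$, changes $\Sigma(x)$ by
at most $Cp\,e^{-\dist(x,\Gamma)}+o\leq C_\delta pY+o$. Take $p$ with
$C_\delta p\leq\rho$. It then suffices to prove the bounds with
$\Sigma=\mathcal{A}(\sigma/\varkappa-I)$, for every admissible
configuration with pattern $\omega$.

If $|G\cap Q_8|$ is below a small constant, every small cube in $Q_8$
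meets an occupied cell. Then all these cells have one sign, there are
no exposed points near $x$, and $\Sigma(x)=0$. The remaining terms of
$E+\chi(1-\chi)$ are at most $C|G\cap Q_8|$. As $E\leq C$ always,
\begin{equation}\label{triv}
 E+\chi(1-\chi)\leq C|G\cap Q_8|,
\end{equation}
which gives the first bound.

For the second, let $s>0$. We may suppose that $X$ is smaller than any
chosen function of $\rho$. Call $(y,h(y))$ {\it tight} if
$\omega(y,t)=-1$ for some $t\in(h(y),h(y)+1+\rho^2)$. Otherwise the
interval $(h(y)+1,h(y)+1+\rho^2)$ over $y$ lies in $G\setminus G^+$. If
$Q_{10}$ has no tight point, then $|G\cap Q_8|\leq2\rho^{-2}X$, and
(\ref{triv}) applies.

Suppose that $(y_0,\theta)\in Q_{10}$ is tight. Call $y$ exceptional if
the section of $(G\triangle G^+)\cap Q_{30}$ over $y$ has length at
least $\rho^2$. Such $y$ form a set of measure at most $\rho^{-2}X$.
For $|y-y_0|\leq\rho$, the interval
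$(\theta+C\rho^2,\theta+1-C\rho^2)$ over $y$ is within distance $\ell$
of cells of both signs, and so lies in $G$. If $y$ is not exceptional,
it follows that $|h(y)-\theta|\leq C\rho^2$ and that $(y,h(y))$ is
tight. After $C/\rho$ such steps, we get $|h(y)-\theta|\leq C\rho$ for
all nonexceptional $y$ in the base of $Q_{20}$. Hence the part of
$G\cap Q_{20}$ outside $\{\theta-C\rho<s<\theta+1+C\rho\}$ has volume
less than $\rho^d$. So the $+$ particles are $C\rho$-dense below this
slab, and the $-$ particles are $C\rho$-dense above it.

Consequently, in $Q_{18}$ all $+$ particles lie below $\theta+C\rho$
and all $-$ particles lie above $\theta+1-C\rho$. Near $x$, the sets
$A^+$ and $A^-$ agree with $\{s<\theta\}$ and $\{s>\theta+1\}$ up to
slabs of thickness $C\rho$. At an exposed point of a $+$ particle we
have $\nu\cdot e_d\geq1-C\rho$. As all these outer normals point
upwards, almost every vertical line meets the exposed surface exactly
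once. The same holds for the $-$ particles, with the direction
reversed. Let $\psi=\one_{\theta<s<\theta+1}$. After convolution with
$\eta$, the second term of (\ref{sig}) is thus
$\varkappa[(\eta*\psi)\,e_d\otimes e_d+O(\sqrt\rho)]$, and the first is
$\varkappa[(1-\eta*\psi)I+O(\rho)]$. Therefore
$\Sigma=-\Pi\,\mathcal{A}(\eta*\psi)+O(\sqrt\rho)$. Both $g$ and
$-\partial_s\chi$ equal $\mathcal{A}(\eta*\psi)+O(\rho)$, and
$\nabla_y\chi=O(\rho)$. Hence $E\leq C\sqrt\rho$, while $Y\geq1/C$.
\end{proof}

Lemmas~\ref{excess} and~\ref{flat}, with $|s|\leq\rho s^2+1/\rho$, yield
\begin{equation}\label{D}
 \cD:=\Big\langle\int\big[(1+s^2)E+|s|\chi(1-\chi)\big]ds\Big\rangle
 \leq(C\sqrt\rho+C_\rho\delta)\cH+C' .
\end{equation}

\subsection{The infrared bound}

Define the height function $v=v^+-v^-$ on $\T$ by
\[
 v^+=\int_0^\infty\chi\,ds,\qquad v^-=\int_{-\infty}^0(1-\chi)\,ds .
\]
Its spatial mean is $\bar v\in[0,1)$. We first show that $v$ controls
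the width, although the interface need not be a graph.

\begin{lemma}\label{graph}
For every large $K$,
$\cH\leq2\langle v^2\rangle+CK^4\cD+CK^{-1}\cH+C'$.
\end{lemma}
\begin{proof}
Since $0\leq g\leq E-\partial_s\chi$, we have
$\int_0^\infty s^2g\leq2\int_0^\infty s\chi+\int_0^\infty s^2E$, and
also $\partial_s\chi\leq E$. By the latter,
\[
 (v^+)^2\geq2\int_0^\infty\chi(s)\int_{s/2}^s\chi(t)\,dt\,ds
 \geq\int_0^\infty s\chi^2\,ds-\frac32\int_0^\infty s^2E\,ds .
\]
The same holds for $1-\chi$ and $s<0$. As
$\cH\leq\langle\int s^2g\,ds\rangle$, we obtain
\[
 \cH\leq2\langle v^2\rangle+4\langle v^+v^-\rangle+C\cD .
\]
It remains to estimate
\[
 \langle v^+v^-\rangle=\int_0^\infty\!\!\int_0^\infty
 \big\langle\chi(t)(1-\chi(-t'))\big\rangle\,dt'\,dt .
\]
We treat $t'\leq t$, the other case being alike. By (\ref{var}),
\begin{equation}\label{tail}
 \int_0^\infty t\,\big\langle\chi(t)+1-\chi(-t)\big\rangle\,dt\leq\cH+C' .
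\end{equation}
So the region where $t<1$ or $t'<t/K$ contributes at most $\cH/K+C'$.

For the other $t$, $t'$, tile $\T$ by cubes of side $R$, where $R$ is
the smaller of $L$ and the power of $2$ in $[K^2t,2K^2t)$. Let
$\bar\chi(s)$ be the average of $\chi(\cdot,s)$ over one cube, and put
\[
 a=\bar\chi(t),\qquad b=1-\bar\chi(-t'),\qquad c=\bar\chi(Kt)+1-\bar\chi(-Kt).
\]
The variation of $\bar\chi$ on $[-Kt,Kt]$ is at least $2a+2b-1-c$.
Suppose that it exceeds $5/2$. If $R<L$, then (\ref{var}) gives
$|G\cap Q|\geq2.47R^n$ for a box with $|\partial Q|\leq(2+C/K)R^n$. If
$R=L$, it gives $|G|\geq2.47L^n$. By Lemma~\ref{box} and (\ref{glob}),
these events have probability at most $C'e^{-R}$. Otherwise
$2(1-a)+2(1-b)+c\geq1/2$, so that
\[
 ab\leq4a(1-a)+4b(1-b)+2c .
\]
By the Poincar\'e inequality, the average of $|\chi-\bar\chi|$ over the
cube is at most $CR$ times that of $E$. We can therefore remove the
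bars and get
\begin{align*}
 \big\langle\chi(t)(1-\chi(-t'))\big\rangle\leq{}&
 C\sum_{s\in\{t,-t'\}}\big\langle\chi(s)(1-\chi(s))+K^2tE(s)\big\rangle\\
 &+2\big\langle\chi(Kt)+1-\chi(-Kt)\big\rangle+C'e^{-\min\{t,L\}}.
\end{align*}
Integrate over $t/K\leq t'\leq t$ and $1\leq t\leq N$; for $t>N$ the
left-hand side vanishes. By (\ref{tail}), the result is at most
$CK^4\cD+CK^{-2}\cH+C'$.
\end{proof}

\begin{lemma}\label{IR}
With $k$ running over $(2\pi/L)\Z^n$,
\[
 \langle v^2\rangle\leq C\cD+C'\Big(1+L^{-n}\sum_{0<|k|\leq1}|k|^{-2}\Big).
\]
\end{lemma}
\begin{proof}
Let $\widetilde\Sigma(\xi)=\int e^{-i\xi\cdot x}\Sigma(x)\,dx$, the
integral being over the torus, where $\xi=(k,q)$ and
$q\in(2\pi/N)\Z$. The random centering changes only the phase of
$\widetilde\Sigma(\xi)$. Apply Proposition~\ref{fisher} with
$D(x)=\min\{\dist(x,\cK),\sqrt L/4\}$, with $\tau=\cos(\xi\cdot x)$ and
$\tau=\sin(\xi\cdot x)$, and with each basis vector $e$. By
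(\ref{glob}),
\[
 \E\one_\Omega|\widetilde\Sigma(\xi)\xi|^2\leq C'|\xi|^2L^n .
\]
Take the scalar product of $\widetilde\Sigma(\xi)\xi$ with $(k,-q)$.
Since $\Sigma$ is symmetric, the mixed terms cancel, and we get
\begin{equation}\label{sym}
 \big\|k\cdot\widetilde\Sigma(\xi)k-q^2\widetilde\Sigma_{dd}(\xi)\big\|_{L^2(\Omega)}
 \leq C'(|k|^2+q^2)L^{n/2}.
\end{equation}

Let $m$ be smooth, even, supported in $[-1,1]$, and equal to $1$ near
$0$. Put $u_k(s)=s\,m(|k|s)\,m(|k|)$ and
$\hat f(k,s)=L^{-n}\int e^{-ik\cdot y}f(y,s)\,dy$. For $k\neq0$ and a
matrix field $f$, set
\[
 \mathcal{N}_k(f)=|k|^{-2}\int\big[u_k\,k\cdot\hat f(k,s)k+u_k''\,\hat f_{dd}(k,s)\big]ds .
\]
Only $|s|\leq L/2\pi$ contributes. By scaling, the Fourier coefficients
$c_q$ of $u_k$ on $\R/N\Z$ obey $\sum_q|c_q|(|k|^2+q^2)\leq C|k|$. Thus
(\ref{sym}) and the triangle inequality give
\begin{equation}\label{noise}
 \E\one_\Omega|\mathcal{N}_k(\Sigma)|^2\leq C'L^{-n}|k|^{-2}\one_{|k|\leq1}.
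\end{equation}
On the other hand,
$\mathcal{N}_k(\Pi\partial_s\chi)=-\int u_k'\hat\chi\,ds$ and
$\hat v(k)=\int\hat\chi\,ds$. Hence
\begin{equation}\label{main}
 \hat v(k)=-\mathcal{N}_k(\Sigma)+\int(1-u_k')\hat\chi\,ds
 +\mathcal{N}_k(\Sigma-\Pi\partial_s\chi),\qquad k\neq0 .
\end{equation}
By Parseval's identity and (\ref{noise}), it remains to show that the
last two terms contribute at most $C\cD+C'$.

As functions of $k$, each of $u_k'(s)$, $u_k(s)/s$ and
$u_k''(s)/(s|k|^2)$ is smooth and supported at the scale $1/(1+|s|)$.
For $s$ in $I_i=\{2^i\leq1+|s|<2^{i+1}\}$, they are therefore symbols
of convolution kernels bounded by the periodization $P_i$ of
$C2^{-in}(1+2^{-i}|y|)^{-n-2}$.

Since $u_0'=1$, the second term of (\ref{main}) is the Fourier
coefficient of $\int(\chi-\kappa_s*\chi)\,ds$, where $\kappa_s$ is such
a kernel with integral $1$. The integrand is bounded by $C$, and its
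$L^1(\T)$ norm is at most $C(1+|s|)\|\nabla_y\chi(\cdot,s)\|_1$. So this
function is bounded by $\sum_i2^if_i$, where
\begin{equation}\label{fi}
 0\leq f_i\leq C,\qquad\langle f_i\rangle\leq C\Big\langle\int_{I_i}E\,ds\Big\rangle .
\end{equation}
For such functions,
\begin{equation}\label{sum}
 \Big\langle\Big(\sum_i2^if_i\Big)^2\Big\rangle
 \leq2\sum_{i'\leq i}2^{i+i'}\langle f_if_{i'}\rangle
 \leq C\sum_i4^i\langle f_i\rangle\leq C\cD .
\end{equation}

In the third term of (\ref{main}), the entries of $k\otimes k/|k|^2$
are bounded and independent of $s$, so Parseval's identity lets us drop
them. What remains are finitely many functions bounded by
$\sum_i2^i\tilde f_i$, where $2^i\leq L/2$ and
$\tilde f_i=2P_i*\int_{I_i}E\,ds$. By the first bound of
Lemma~\ref{flat},
\[
 \tilde f_i(y)\leq C+C\sum_Q\alpha_Q(y)\,2^{-in}|G\cap Q| .
\]
Here $Q$ runs over a tiling of the cylinder by cubes of side $2^i$, and
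the weights $\alpha_Q(y)\geq0$ are nonrandom with sum at most $1$. By
Lemma~\ref{box}, $\E\one_\Omega(|G\cap Q|-2|\partial Q|)_+^2\leq C'$.
Hence $\tilde f_i=f_i+r_i$, where $f_i$ obeys (\ref{fi}) and
$\langle r_i^2\rangle^{1/2}\leq C'2^{-in}$. We apply (\ref{sum}) to the
$f_i$. As $n\geq2$, the $r_i$ contribute at most $C'$.
\end{proof}

Combine Lemmas~\ref{graph} and~\ref{IR} with (\ref{D}):
\[
 \cH\leq\big[CK^{-1}+CK^4(\sqrt\rho+C_\rho\delta)\big]\cH
 +C'\Big(1+L^{-n}\sum_{0<|k|\leq1}|k|^{-2}\Big).
\]
Choose $K$, then $\rho$, then $\delta$, so that the square bracket is
at most $1/2$. These choices depend only on $d$. For all large
$\varkappa$, we conclude that
\begin{equation}\label{upper}
 \cH_L\leq C'\log L\quad(d=3),\qquad\cH_L\leq C'\quad(d\geq4).
\end{equation}

\subsection{The limit $L\to\infty$}

\begin{proof}[Proof of Theorems~\ref{width} and~\ref{four}.]
Return to the original coordinates, in which $\bar v$ is defined on
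$\Omega$ modulo $2N$. Put $\Phi=\one_\Omega(1-|\bar v|)_+$. The $2N$
integer vertical shifts of $\Phi$ sum to $\one_\Omega$, so
$\E\Phi=\PP(\Omega)/2N$. Let $\PP_L=\Phi\PP/\E\Phi$.

We check that $\PP_L$ is almost Gibbs in
$\Lambda=\Lambda_{\lfloor\sqrt L\rfloor}$. Let $\gamma$ have law $\PP$,
and obtain $\gamma'$ by resampling it in $\Lambda$ with
$\mu^\gamma_\Lambda$. The pair is exchangeable. The two backgrounds
agree outside a cube of side $C\sqrt L$. If both configurations are in
$\Omega$, their mean heights thus differ by at most $CL^{d/2-n}$. Also
$\PP(\Phi>0)\leq1/N$. By (\ref{Om}),
\[
 \E|\Phi(\gamma)-\Phi(\gamma')|/\E\Phi\leq CL^{1-d/2}+C'Ne^{-\sqrt L}\longrightarrow0 .
\]
Hence $\PP_L$ differs by $o(1)$ in total variation from its resampled
version, which is Gibbs in $\Lambda$.

Under $\PP_L$, the interface is a centered one shifted by at most one
layer, and its law is invariant under horizontal integer shifts. By
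Chebyshev's inequality, its contour has a block at height $|s|\geq t-1$
in a given column with probability at most $C'(\cH_L+1)/t^2$. Since
$\Phi$ is $\cG$-measurable, Lemma~\ref{gas}(a) still applies to the
small contours. So there is an integer $t_L\leq C'\sqrt{\cH_L+1}$ such
that
\begin{equation}\label{prof}
 \PP_L(B^+_{-t})\geq3/4,\qquad\PP_L(B^-_t)\geq3/4
\end{equation}
for all integers $t\in[t_L,L]$.

For $d\geq4$, the numbers $t_L$ are bounded by (\ref{upper}). Any local
limit point of the $\PP_L$ is a Gibbs measure with the property claimed
in Theorem~\ref{four}.

For $d=3$, (\ref{upper}) gives $t_L\leq C'\sqrt{\log L}$. Apply
(\ref{rate}) in $\Lambda$ to the indicator of $B^+_{-t_L}$, with
$r=2t_L+3$ and a vertical shift of length $2t_L$. By (\ref{prof}),
\[
 \tfrac12\leq\PP_L(B^+_{-t_L})-\PP_L(B^+_{t_L})\leq C't_L/\sqrt{\log L}+o(1).
\]
Thus $\cH_L\geq c'\log L$. Together with (\ref{upper}), this proves
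Theorem~\ref{width}.
\end{proof}

\section{Concluding remarks}

By Theorems~\ref{three} and~\ref{four}, together with~\cite{Ri} for
$d=2$, the dynamics (\ref{gen}) in dimension $d\geq2$ has inhomogeneous
reversible states at large activity if and only if $d\geq4$. A kinetic
equation such as (\ref{kin}) cannot detect this distinction through its
planar solutions. For $d=3$, the bound (\ref{rate}) shows that no
boundary condition at distance $L$ can produce, near the origin, a
density profile narrower than a multiple of $\sqrt{\log L}$. By
(\ref{prof}), a profile of this width does occur.

The two halves of the argument use different symmetries. Section~3
relies on translation invariance and on the decay of correlations
within the phases. Section~4 also needs the hard core to be a ball,
which makes $\sigma$ symmetric in (\ref{sym}). Without this, one would
control only the vertical force, which is close to $\nabla v$, and a
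small error in $\nabla v$ gives no control of $v$ at long distances.

All our results require $\varkappa$ to be large. We have not proved
them throughout the coexistence region, and we have not identified the
constant in front of $\log L$ or the scaling limit of the height. We
also make no claim about stationary states of (\ref{gen}) which are not
reversible.

\end{document}
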